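\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\local}{$\mathsf{LOCAL}$}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}:}

\title{Deterministic Distributed Maximal Matching\\ in Logarithmic Time, and Below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster deterministic algorithms for matching in the \local{} model. They let a
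small part of the graph fail in each phase, and retry that part while the rest moves on.
For $n$-node graphs of maximum degree $\Delta$, we obtain the following.
\begin{itemize}
\item A maximal matching in $O(\log n)$ rounds, in every graph. This improves on the
$O(\log^2\Delta\cdot\log n)$ rounds of Fischer [DISC'17] and on the recent
$O(\log n\cdot\log^2\log n)$ rounds of Brandt, Latypov, and Schneider. It equals the bound
of the classic randomized algorithms from 1986.
\item A maximal matching in $O(\log n/\log\log n)$ rounds whenever
$\log\Delta\le\log^{1/2-\eps}n$ for a constant $\eps>0$. This meets the lower bound of
Balliu et al.\ [FOCS'19]. In this range of degrees, the deterministic complexity is therefore
$\Theta(\min\{\Delta+\log^*n,\ \log n/\log\log n\})$.
\item A $(2+\eps)$-approximate maximum matching, for constant $\eps>0$, in
$O(\log n/\log^2\log n)$ rounds, and also in $O(\log\Delta/\log\log\Delta+\log^{2/3}n)$
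rounds. The previous deterministic bound in terms of $n$ was $O(\log n)$.
\end{itemize}
\end{abstract}

\section{Introduction and Related Work}

Our setting is the \local{} model \cite{Lin92}. The nodes of a simple graph $G=(V,E)$ talk to
their neighbors in synchronous rounds, with no bound on message size or local computation.
They have distinct identifiers from $\{1,\dots,n\}$ and know $n$. A polynomially larger
identifier space is covered by replacing $n$ with a power of $n$. For bounds that mention
$\Delta$, the nodes also know an upper bound $\Delta\in[4,n]$ on the degrees.

\subsection{Broader Context, and the Price of Rounding}

Randomized algorithms that find a maximal matching in $O(\log n)$ rounds have been known since
1986 \cite{II86,Lub86,ABI86}. Deterministic algorithms have approached this bound slowly.
Ha\'n\'ckowiak, Karo\'nski, and Panconesi \cite{HKP99} achieved $O(\log^4n)$ rounds. Fischer
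\cite{Fis17} achieved $O(\log^2\Delta\cdot\log n)$ by rounding fractional matchings. Ghaffari
and Grunau reached $\widetilde O(\log^{5/3}n)$ \cite{GG24} and then
$\widetilde O(\log^{8/5}n)$ \cite{GG26}. The best bound so far,
$O(\log n\cdot\log^2\log n)$, is due to Brandt, Latypov, and Schneider \cite{BLS26}. On the
other side, every deterministic algorithm needs $\Omega(\log^*n)$ rounds \cite{Lin92} and
$\Omega(\min\{\Delta,\log n/\log\log n\})$ rounds \cite{BBH21}.

The algorithms of \cite{Fis17} and \cite{BLS26} both have $O(\log n)$ phases, and each phase
pays for a rounding that may lose only a constant factor. This price is $O(\log^2\Delta)$ in
the former and $O(\log^2\log n)$ in the latter. We remove it.

\subsection{Our Results}

\subsubsection{Maximal Matching}

\begin{theorem}\label{thm:main}
A maximal matching of any graph can be computed deterministically in $O(\log n)$ rounds.
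\end{theorem}

For a wide range of degrees we can go further, down to the lower bound.

\begin{theorem}\label{thm:opt}
For every $2\le K\le n$, a maximal matching can be computed deterministically in
\[O\Big(\frac{\log n}{\log K}+K\cdot\log\Delta\cdot\log(\Delta\log n)\Big)\]
rounds. In particular, for every constant $0<\eps<1/2$, the choice $K=\log^\eps n$ gives
$O(\log n/\log\log n)$ rounds whenever $\log\Delta\le\log^{1/2-\eps}n$.
\end{theorem}

\noindent We add three comments on these theorems.
\begin{itemize}
\item Together with the $O(\Delta+\log^*n)$-round algorithm of \cite{PR01} and the lower bounds
above, Theorem~\ref{thm:opt} shows that the deterministic complexity of maximal matching is
$\Theta(\min\{\Delta+\log^*n,\ \log n/\log\log n\})$ for all
$\Delta\le2^{\log^{1/2-\eps}n}$.
\item One would like to have $O(\log n/\log\log n)$ rounds for all $\Delta$. We do not prove
this. For large degrees, a factor $\log\log n$ remains between Theorem~\ref{thm:main} and the
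lower bound.
\item Unlike the algorithms of \cite{Fis17}, ours use large messages and exhaustive local
computation.
\end{itemize}

The randomized bound $O(\log\Delta+\log\log n\cdot\log^2\log\log n)$ of \cite{BLS26} improves
accordingly.

\begin{corollary}\label{cor:rand}
A maximal matching can be computed with high probability in $O(\log\Delta+\log\log n)$ rounds.
\end{corollary}

By the $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ lower bound of Khoury and Schild \cite{KS25},
this is optimal for $\log n\le\Delta\le2^{\sqrt{\log n}}$.

\subsubsection{Approximate Maximum Matching}

\begin{theorem}\label{thm:apx}
For every $0<\eps\le1/2$, a $(2+\eps)$-approximate maximum matching can be computed
deterministically in
\[O\Big(\min\Big\{\frac{\log\Delta}{\log\log\Delta}+\log^{2/3}n,\
\frac{\log n}{\log^2\log n}\Big\}\cdot\log\frac1\eps\Big)\]
rounds.
\end{theorem}

For constant $\eps$, the earlier deterministic bounds are $O(\log^2\Delta+\log^*n)$
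\cite{Fis17}, whose $\Delta$-dependency was improved to $\widetilde O(\log^{3/2}\Delta)$ in
\cite{GG26}, and $O(\log n)$, due to Bourreau and Brandt \cite{BB26}. In terms of $n$,
Theorem~\ref{thm:apx} equals the randomized bound of Davies-Peck \cite{Dav26}.

\subsection{Related Work, and Ideas That We Borrow}

The closest work is \cite{BLS26}, and the following idea is from there. One fixes a universal
table with many candidate random strings per node. In any graph, few bad selections of
candidates are pairwise disjoint. After a maximal disjoint family of them is discarded, the
nodes can choose among the remaining candidates without coordination. Lemmas~\ref{lem:sample}
and~\ref{lem:sim} extend this idea, the first to short tables and sublogarithmic radius, the
second to processes with many dependent steps.

The choice of radii in Lemma~\ref{lem:sim} saves a factor $\log\log n$ by using many scales at
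once. It is inspired by the decomposition of \cite{Dav26}. Lemma~\ref{lem:round} is a variant of
local rounding by defective colorings \cite{GK21,FGG23}, with the color reduction of
\cite{Lin92,Kuh09}. Pipelined derandomized sampling appears in \cite{GG24}. Measuring the
progress of a proposal algorithm by counting two-hop paths goes back to \cite{BEPS16}.

\section{Our Method, in a Nutshell}

\paragraph{Pipelining} We make the graph of unmatched nodes sparser level by level. Suppose that
one level can be passed in $T$ rounds by all but a $2^{-s}$-fraction of the nodes. If failed nodes
retry while the others advance, then $L$ levels take $O(LT+(T/s)\log n)$ rounds. So a level may
be slow, provided that its failure fraction is correspondingly small.

\paragraph{Small and Moderate Degrees} In $O(\log_Kn)$ rounds we compute subgraphs that behave
like random samples of $G$ at the rates $2/\Delta,4/\Delta,\dots,1$. Once the unmatched nodes are
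independent in one sample, they induce a sparse graph in the next. Peeling this sparse graph
gives $s/T=\Omega(\log K)$, and hence Theorem~\ref{thm:opt}. For $\log\Delta=O(\log^{0.9}n)$ we
need shorter levels. We obtain them from a rounding procedure that loses a small polynomial
factor but needs only logarithmically many rounds.

\paragraph{High Degrees} Here we run a randomized proposal algorithm on table entries. The same
rounding procedure forms groups of average size $2^{\Omega(\tau)}$ in $O(\tau)$ rounds, and each
group uses one seed per step. To tell which seeds are bad, a group needs information from far
away, which arrives late. But there are so few groups that it can guard against \emph{all} seed
choices that it has not yet heard of. A step then costs $O(\log n/(\tau\log\log n))$ rounds, and
these costs add up to $O(\log n)$.

\section{Preliminaries}

\paragraph{Notation} Logarithms are to base 2, and $n$ exceeds a sufficiently large constant. We
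write $N(v)$ for the neighborhood of $v$, $B(v,r)$ for the ball of radius $r$, and $V(M)$ for the
nodes covered by a matching $M$. For numbers $x_e$ we put $x(S)=\sum_{e\in S}x_e$. A graph is
\emph{$a$-sparse} if each node set $U$ spans at most $a|U|$ edges; always $a\ge1$. Matched nodes
keep relaying messages.

\paragraph{Tables} Twice we show, by the probabilistic method, that some table of numbers from
$[0,1]$ works for all inputs. The table depends only on parameters known to all nodes. Its entries
are only compared with finitely many rational thresholds. So all nodes can find the same table by
exhaustive search, without communication.

\paragraph{Peeling} A round of \emph{$K$-peeling} in an $a$-sparse graph removes all nodes of
current degree at most $2Ka$ \cite{BE10}. At most a $1/K$-fraction of the nodes survive a round.
Ordering the removed nodes by removal time, and then by identifier, gives an acyclic orientation
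of the edges among them with out-degree at most $2Ka$.

\medskip
We use the following known results.

\begin{lemma}[\cite{PR01}, see also \cite{BE10}]\label{lem:PR}
Given an acyclic orientation with out-degree at most $D$, a maximal matching can be computed
deterministically in $O(D+\log^*n)$ rounds.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.4]{BMN25}}]\label{lem:hall}
Consider a bipartite graph on $\poly(n)$ nodes whose left nodes have degree at least $d$ and whose
right nodes have degree at most $r<d$. A matching that covers all left nodes can be computed
deterministically in $O(\lceil\log_{d/r}n\rceil)$ rounds.
\end{lemma}

\begin{lemma}[Efron--Stein and McDiarmid, see \cite{BLM13}]\label{lem:conc}
Let $g$ be a bounded function of $m$ independent variables.
(i) If $g^{(i)}$ is any bounded function that does not depend on the $i$-th variable, for
$i=1,\dots,m$, then $\operatorname{Var}g\le\sum_i\mathbb E(g-g^{(i)})^2$.
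(ii) If changing one variable changes $g$ by at most $1$, then
$\Pr[g>\mathbb Eg+t]\le e^{-2t^2/m}$.
\end{lemma}

\section{Maximal Matching in Sublogarithmic Time}

This section proves Theorem~\ref{thm:opt}. Its two tools, pipelining and sampling, are used again
later.

\subsection{Pipelining}

A \emph{family} is a nonempty collection of node sets that is closed under taking subsets.

\begin{definition}[Reduction]
Let $\cP\supseteq\cQ$ be families. A \emph{reduction from $\cP$ to $\cQ$ of strength $s$} is a
deterministic algorithm that receives sets $A\subseteq U$ with $U\in\cP$ and
$U\setminus A\in\cQ$. It outputs a matching $M$ of $G[U]$ and a set $Z\subseteq U$ such that
\[U\setminus(V(M)\cup Z)\in\cQ,\qquad|Z|\le2^{-s}|A|,\qquad|M|\le2^s|A|.\]
\end{definition}

Note that $Z$ is empty if $s>\log n$.

\begin{lemma}[Pipelining Lemma]\label{lem:pipe}
Let $\cP_0\supseteq\dots\supseteq\cP_L$ be families and let $s\ge6$. Suppose that for each $i$ there
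is a $T$-round reduction from $\cP_{i-1}$ to $\cP_i$ of strength $s$. Then for every $s'\ge2Ls$
there is an $O(Ts'/s)$-round reduction from $\cP_0$ to $\cP_L$ of strength $s'$.
\end{lemma}

\begin{proof}
Each unmatched node $v\in U$ has a level $\ell(v)$, initially $0$ on $A$ and $L$ elsewhere. Let $U_i$
be the set of unmatched nodes of level at least $i$, and let $A_i=U_{i-1}\setminus U_i$ for
$1\le i\le L$. We maintain $U_i\in\cP_i$ for all $i$. This holds initially.

In one stage, we run the $i$-th reduction on $(A_i,U_{i-1})$, for all $i$ in parallel, and obtain
$M_i$ and $Z_i$. If an edge of $M_i$ shares a node with an edge of some $M_j$ with $j<i$, we discard
it and add its endpoints to $Z_i$. The edges that are not discarded form a matching, which we add
to the output. The new level of an unmatched node $v$ is the minimum of $L$, of $\ell(v)+1$, and of
all $i-1$ with $v\in Z_i$. For $i\ge1$, the new set $U_i$ is contained in
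$U_{i-1}\setminus(V(M_i)\cup Z_i)$, so the invariant is preserved.

Let $\beta=4^s$ and $\Phi=\sum_{i=1}^L\beta^{L-i}|A_i|$. An edge of $M_j$ meets at most two edges of
$M_i$, so $|Z_i|\le2^{-s}|A_i|+4\cdot2^s\sum_{j<i}|A_j|$. The new set $A_i$ is contained in
$A_{i-1}\cup Z_i$, where $A_0=\emptyset$. Hence a stage multiplies $\Phi$ by at most
\[\frac1\beta+2^{-s}+\frac{4\cdot2^s}{\beta-1}\le7\cdot2^{-s}\le2^{-s/2}.\]
Initially $\Phi=\beta^{L-1}|A|\le2^{s'}|A|$. After $\lceil4s'/s\rceil$ stages, we output the set $Z$ of
unmatched nodes of level below $L$. It has size at most $\Phi\le2^{-s'}|A|$. Each stage adds at most
$2^s\Phi$ edges, so $|M|\le2^{s+1}\beta^{L-1}|A|\le2^{s'}|A|$.
\end{proof}

\subsection{Deterministic Sampling}

A \emph{sampling instance} is a graph of maximum degree at most $\Delta$ in which each node $v$ has an
integer $0\le m_v\le\Delta$ and, if $m_v>0$, a probability distribution $\mu_v$ on $N(v)$. The
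probabilities are fractions with denominators at most $n^3$. Put
$p(S,Y)=\sum_{v\in S}m_v\mu_v(Y)$.

\begin{lemma}[Sampling Lemma]\label{lem:sample}
Let $2\le K\le n$. In $O(\log_Kn)$ rounds, each node $v$ can deterministically choose $m_v$ samples from
$N(v)$, with repetitions, such that for all $S,Y\subseteq V$, the number $X(S,Y)$ of samples of nodes
of $S$ that lie in $Y$ satisfies
\[|X(S,Y)-p(S,Y)|\le\tfrac12p(S,Y)+k(|S|+|Y|).\]
Here $k=\Theta(K\log(\Delta\log n))$ is an integer that depends only on $K$, $\Delta$, and $n$.
\end{lemma}

\begin{proof}
The identifiers of $v$ and its neighbors, together with $m_v$ and $\mu_v$, can be written with
$q=\Theta(\Delta\log n)$ bits. Let $Q=2\Delta^5q$ and $k_0=2\ln(48\Delta^2Q)$.

\paragraph{Step 1, The Table} For each identifier $v$ and \emph{seed} $\omega\in\{1,\dots,Q\}$, the table
has $\Delta$ independent uniform entries. Node $v$ turns the first $m_v$ of them into independent
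samples from $\mu_v$ by inverting the distribution function, with the neighbors sorted by identifier.
If $X$ of these samples lie in $Y$ and $p=m_v\mu_v(Y)$, let
\[\err_v(\omega,Y)=\max\{0,\ |X-p|-p/2\}.\]
This number is at most $\Delta$, and depends on $Y$ only through $Y\cap N(v)$. From
$\mathbb Ee^{\lambda X}\le\exp(p(e^\lambda-1))$ with $\lambda=\pm\frac12$, we get
$\mathbb Ee^{(X-3p/2)/2}\le1$ and $\mathbb Ee^{(p/2-X)/2}\le1$. Hence $\mathbb Ee^{\err_v/2}\le3$.

A \emph{test} consists of sets $S,Y$ and a seed $\omega_v$ for each $v\in S$. Its \emph{size} is $|S|+|Y|$,
and its \emph{error} is $\sum_{v\in S}\err_v(\omega_v,Y)$. It is \emph{connected} if the bipartite graph
that the edges define between a copy of $S$ and a copy of $Y$ is connected. It is \emph{bad} if it is
connected and its error exceeds $k_0$ times its size. A test of size $j$ is bad with probability at most
$(3e^{-k_0/2})^j$. Tests are \emph{disjoint} if they share no pair $(v,\omega_v)$. Pairwise disjoint tests
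are bad independently.

We claim that some table has the following property.
\begin{quote}
$(*)$ For every instance and every node set $C$, any pairwise disjoint bad tests with $S\subseteq C$
have total size at most $q|C|$.
\end{quote}
Only the data of the nodes in $C$ matter. For $|C|=c$ there are at most $2^{qc}$ choices of these data.
Fix one, and count the collections of connected tests of total size $j$, each rooted at a node of its
set $S$. There are at most $2^{c+j}$ ways to choose the roots, $2^j$ ways to choose the sizes,
$\Delta^{2j}$ ways to choose the connected sets, and $Q^j$ ways to choose the seeds. So some disjoint
collection of total size $j$ is entirely bad with probability at most
$2^c(12\Delta^2Qe^{-k_0/2})^j=2^c4^{-j}$. As $\sum_{c\ge1}2^{qc}\sum_{j>qc}2^c4^{-j}<1$, the claim
follows. Fix such a table.

\paragraph{Step 2, Penalties} We show that every instance has penalties $z(v,\omega)\in[0,\Delta]$ whose
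average $\bar z(v)$ over the seeds is at most 1 for each $v$, and such that every test satisfies
\begin{equation}\label{eq:pen}
\sum_{v\in S}\err_v(\omega_v,Y)\le2k_0(|S|+|Y|)+\sum_{v\in S}z(v,\omega_v).
\end{equation}
The penalties that satisfy \eqref{eq:pen} form a compact convex set. By the minimax theorem, it suffices
to find one with $\sum_vw_v\bar z(v)\le1$ for each probability vector $w$ on the nodes.

Let $w'_v=\max_uw_u\Delta^{-2\dist(u,v)}$. Then $w'\ge w$ and $\sum_vw'_v\le2$. Form the classes
$C_i=\{v:\Delta^{-4(i+1)}<w'_v\le\Delta^{-4i}\}$ for $i\ge0$, and one more class for $w'_v=0$. The neighbors
of any node lie in at most two classes. For each class $C$, choose a maximal collection of pairwise
disjoint bad tests with $S\subseteq C$. Put $z=\Delta$ on the pairs $(v,\omega_v)$ of these tests, and $z=0$
elsewhere. By $(*)$,
\[\sum_vw_v\bar z(v)\le\sum_i\Delta^{-4i}\cdot\frac{\Delta q|C_i|}Q\le\frac{2\Delta^5q}Q=1.\]
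To check \eqref{eq:pen}, first remove from $S$ the nodes with penalty $\Delta$, which pay for their own
error. Split the rest of $S$ by class, give each part its neighbors in $Y$, and split further into
connected tests. By maximality none of these is bad. Each node of $Y$ occurs in at most two of them, so
\eqref{eq:pen} holds.

\paragraph{Step 3, Averaging Local Penalties} Let $\kappa=\sqrt K$ and $R=\lceil\log_\kappa n\rceil$. Each
node $c$ computes penalties $z_c$ for the instance formed by the edges that touch $B(c,R)$, with $m_v$ set
to $0$ outside this ball. Let $\pi_v$ be the probability distribution on $B(v,R)$ with $\pi_v(c)$
proportional to $\kappa^{-\dist(v,c)}$. Node $v$ chooses a seed with
$\sum_c\pi_v(c)z_c(v,\omega_v)\le1$, which exists by averaging. This takes $O(R)$ rounds.

Let $\Sigma_v=\sum_{c\in V}\kappa^{-\dist(v,c)}$. The terms outside $B(v,R)$ sum to at most 1, so those
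inside sum to at least $\Sigma_v/2$. For $v\in N(u)$ we have $\Sigma_v\ge\Sigma_u/\kappa$, and therefore
$\pi_v(c)\le2K\kappa^{-\dist(u,c)}/\Sigma_u$. It follows that $\sum_c\max_{v\in N(u)}\pi_v(c)\le2K$.

Given $S$ and $Y$, let $S_{c,y}=\{v\in S:\pi_v(c)>y\}$. Apply \eqref{eq:pen} for $z_c$ to the sets $S_{c,y}$
and $Y\cap N(S_{c,y})$. Integrating over $y>0$ and summing over $c$ gives
\[\sum_{v\in S}\err_v(\omega_v,Y)\le2k_0|S|+4k_0K|Y|+|S|.\]
The lemma follows with $k=\lceil4k_0K\rceil$.
\end{proof}

\begin{lemma}\label{lem:hier}
Let $L=\lceil\log\Delta\rceil$. In $O(\log_Kn)$ rounds one can compute subgraphs $H_1,\dots,H_L$ of $G$,
with $H_L=G$, that have the following property. Let $\cI_i$ be the family of node sets that are independent
in each of $H_1,\dots,H_i$. Then $H_i[U]$ is $16k$-sparse for every $U\in\cI_{i-1}$, where $k$ is as in
Lemma~\ref{lem:sample}.
\end{lemma}

\begin{proof}
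For all $i<L$ in parallel, apply Lemma~\ref{lem:sample} with uniform $\mu_v$ and
$m_v=\lceil2^{i-L}\deg(v)\rceil$. Let $H_i$ join each node to its samples. If $U$ spans $e(U)$ edges of $G$,
then in the $i$-th instance
\[2^{i-L+1}e(U)\le p(U,U)\le2^{i-L+1}e(U)+|U|.\]
Let $U\in\cI_{i-1}$. Then $2^{i-L}e(U)\le4k|U|$. For $i=1$ this follows from the degree bound. For $i>1$ it
holds because $X(U,U)=0$ in instance $i-1$. This settles the case $i=L$. For $i<L$, it shows that $U$ spans
at most $\frac32(8k+1)|U|+2k|U|\le16k|U|$ edges of $H_i$. The same applies to all subsets of $U$.
\end{proof}

\subsection{Wrap-Up: Meeting the Lower Bound}\label{sec:wrap1}

In a reduction from $\cI_{i-1}$ to $\cI_i$, the graph $H=H_i[U]$ is $a$-sparse for $a=16k$, and $A$ is a
vertex cover of $H$. It suffices to find a matching $M$ of $H$ and a small set $Z$ such that $V(M)\cup Z$ is a
vertex cover of $H$. The bound $|M|\le|A|$ is then automatic.

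\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Let $T=\lceil Ka\rceil$. Run $T+2$ rounds of $K$-peeling on $H$, and let $Z$ be the set of survivors. The set
$R$ of nodes outside $A$ that survive the first round satisfies $2Ka|R|\le a(|R|+|A|)$, so $|R|\le|A|$. Hence
$|Z|\le2|A|K^{-T-1}\le K^{-T}|A|$. By Lemma~\ref{lem:PR}, a maximal matching of $H-Z$ takes
$O(Ka+\log^*n)=O(T)$ rounds. This is a reduction of strength $s=T\log K$.

Apply Lemma~\ref{lem:pipe} to $\cI_0\supseteq\dots\supseteq\cI_L$ with $s'=2Ls+\log n$ and $A=U=V$. After
$O(LT+\log_Kn)$ rounds, the unmatched nodes are independent in $H_L=G$. We have
$LT=O(K^2\log\Delta\cdot\log(\Delta\log n))$. Running this algorithm with $\max\{2,\sqrt K\}$ in place of $K$
gives the theorem.
\end{proof}

\section{Maximal Matching in Logarithmic Time}

We now prove Theorem~\ref{thm:main}. Section~\ref{sec:round} gives the rounding procedure.
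Section~\ref{sec:mid} uses it to handle degrees up to $2^{O(\log^{0.9}n)}$, and Section~\ref{sec:high} uses it
to reduce larger degrees.

\subsection{Fast Rounding with a Polynomial Loss}\label{sec:round}

Fix a constant $C$, and let $\theta$ be sufficiently large in terms of $C$. A \emph{rounding instance}
consists of
\begin{itemize}
\item \emph{elements} $e$ with distinct $O(\log n)$-bit names and values $p_e\in[\theta^{-C},1]$;
\item a symmetric \emph{conflict} relation $\sim$ between distinct elements, with
$\sum_{f\sim e}p_f\le\theta^{-5}$ for all $e$;
\item a list of \emph{sets} $S$ of elements with $p(S)\ge\theta^3$ and weights $w_S\ge0$;
\item a globally known \emph{price} $\nu\ge0$, which is $0$ unless we specify it.
\end{itemize}
Elements and sets are located at nodes. Each element is within constant distance of the sets that contain it
and of the elements that it conflicts with. Let $w^*=\sum_Sw_S+\nu\sum_ep_e$.

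\begin{lemma}[Rounding Lemma]\label{lem:round}
In $O(\log\theta+\log\log n)$ rounds one can deterministically compute a conflict-free set $X$ of elements such
that $\nu|X|\le3\theta w^*$, and the sets $S$ with $|S\cap X|<p(S)/\theta^2$ have total weight at most
$12w^*/\theta$.
\end{lemma}

\begin{proof}
Start with $x_e=p_e$, and call $e$ \emph{frozen} if $x_e\ge1$. In each step we multiply $x_e$ by $1+\xi_e/2$,
where $\xi_e=0$ for frozen elements and $\xi_e=\pm1$ otherwise. Thus $x_e\le3/2$ throughout. Let
$\gamma=(\sqrt{3/2}+\sqrt{1/2})/2<1$. We perform $T=O(\log\theta)$ steps, where $T$ is the least integer with
$\gamma^T\le\theta^{-C/2-5}$. Fix a constant $\eta>0$, depending only on $C$, with $(1+2\eta)^T\le\theta$. We may
assume $\theta\ge1/\eta$.

\paragraph{The Potential} Let $b_e=\sum_{S\ni e}w_S/p(S)$, so that $\sum_eb_ep_e=\sum_Sw_S$. After $t$ steps, put
\[\Phi_t=\sum_S\frac{w_S\,p(S)}{x(S)+\theta}+\theta^5\sum_e\sum_{f\sim e}b_ex_ex_f
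+\gamma^{-t}\sum_{e\text{ not frozen}}b_e\sqrt{p_ex_e}+\nu\sum_ex_e .\]
Then $\Phi_0\le3w^*$. Write $\bar\Phi_t=\max_{t'\le t}\Phi_{t'}$.

In the first sum we use $1/(1+y)\le1-y+2y^2$ with $y=\sum_{e\in S}\xi_ex_e/(2(x(S)+\theta))\in[-\frac12,\frac12]$.
The diagonal terms of $2y^2$ add up to at most $1/\theta$. In the third sum, $\sqrt{1+\xi_e/2}$ equals $\gamma$
plus a constant multiple of $\xi_e$. We obtain
\begin{equation}\label{eq:step}
\Phi_{t+1}\le(1+1/\theta)\Phi_t+\sum_e\lambda_e\xi_e+\sum_{e\ne f}q_{ef}\xi_e\xi_f,
\end{equation}
where the $\lambda_e$ are computable in $O(1)$ rounds, the last sum is over ordered pairs, and
\[q_{ef}=x_ex_f\Big(\frac12\sum_{S\ni e,f}\frac{w_S\,p(S)}{(x(S)+\theta)^3}
+\frac14\theta^5b_e\cdot\mathbf 1[e\sim f]\Big).\]
We have $\sum_{e\ne f}q_{ef}\le\Phi_t$. In one step, each $q_{ef}$ grows by a factor of at most $\frac94\cdot8=18$.

Suppose that the elements are colored with $O(1)$ colors, and that the monochromatic pairs have total $q$-weight
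at most $\eta\bar\Phi_t$. We go through the colors. Each element $e$ that is not frozen chooses its sign so that
$\xi_e(\lambda_e+\sum_f(q_{ef}+q_{fe})\xi_f)\le0$, where $f$ ranges over the earlier colors. This takes $O(1)$
rounds. By \eqref{eq:step} it gives $\bar\Phi_{t+1}\le(1+2\eta)\bar\Phi_t$, and hence $\Phi_T\le3\theta w^*$.

\paragraph{The Colorings} We maintain such a coloring in amortized constant time per step. Let $P_i=2^{c2^i}$ for a
large integer constant $c$. Let $I=O(\log\log n)$ be such that $P_I^2$ exceeds the number of possible names. We keep
colorings $\chi_0,\dots,\chi_I$, where $\chi_i$ has $P_i^2$ colors and $\chi_I$ is given by the names. At each time
$t\ge0$, we recompute $\chi_i$ for all $i<I$ with $2^i\mid t$, in decreasing order of $i$.

To compute $\chi_i$, identify the $P_i^4$ colors of $\chi_{i+1}$ with the polynomials of degree at most 3 over the
field of order $P_i$. Element $e$ picks a point $y$ of the field that minimizes the sum of $q_{ef}$ over those $f$
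whose polynomial differs from that of $e$ but agrees with it at $y$. Its new color consists of $y$ and the value of
its polynomial at $y$. Distinct polynomials agree at no more than three points. So the pairs that are monochromatic
in $\chi_i$ but not in $\chi_{i+1}$ have weight at most $3\Phi_t/P_i$ at this moment.

At any time $t$, the current $\chi_i$ was computed from the current $\chi_{i+1}$ fewer than $2^i$ steps ago. Hence the
pairs that are monochromatic in $\chi_0$ have weight at most $\sum_i18^{2^i}\cdot3\bar\Phi_t/P_i\le\eta\bar\Phi_t$, if
$c$ is large enough. There are at most $\sum_{i<I}(T/2^i+1)=O(T+\log\log n)$ recomputations, each taking $O(1)$ rounds.

\paragraph{The Output} Let $X$ consist of the frozen elements that conflict with no frozen element. Then
$\nu|X|\le\Phi_T\le3\theta w^*$. An element that is not frozen has $x_e\le\theta^{C/2}\sqrt{p_ex_e}$. The second and
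third sums in $\Phi_T$ therefore give
\[\sum_Sw_S\frac{x(S\setminus X)}{p(S)}=\sum_{e\notin X}b_ex_e\le\theta^{-5}\Phi_T\le3\theta^{-4}w^*.\]
So the sets with $x(S\setminus X)>p(S)/\theta^3$ have weight at most $3w^*/\theta$. By the first sum in $\Phi_T$, the
sets with $x(S)+\theta<3p(S)/\theta^2$ have weight at most $9w^*/\theta$. Since $\theta\le p(S)/\theta^2$, every other
set has $x(S\cap X)\ge\frac32p(S)/\theta^2$, and thus $|S\cap X|\ge p(S)/\theta^2$.
\end{proof}

\subsection{Moderate Degrees}\label{sec:mid}

\begin{lemma}\label{lem:mid}
If $\log\Delta\le2\log^{0.9}n$, a maximal matching can be computed deterministically in $O(\log n)$ rounds.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:hier} with $K=2$, and let $s=\log^{0.1}n$. We give an $O(s)$-round reduction from $\cI_{i-1}$ to
$\cI_i$ of strength $s$. As $L=O(\log^{0.9}n)$, Lemma~\ref{lem:pipe} with $s'=2Ls+\log n$ then completes the proof. As
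in Section~\ref{sec:wrap1}, we are given an $a$-sparse graph $H$ with a vertex cover $A$. Here $a=16k\le\log n$.

Let $\theta=\log^{1/200}n$ and $D=\lceil\log^2n\rceil$. We use Lemma~\ref{lem:round} with $C=500$. For an unmatched node
$v\in A$, let $d_v$ be the minimum of $D$ and its number of unmatched neighbors in $H$. Call $v$ \emph{active} if
$d_v\ge\theta^{19}$. An active node has weight $d_v^{\,\theta^{18}}$, and all other nodes have weight 0. Weights never
increase. We describe a phase of $O(\log\theta)$ rounds that reduces the total weight from $\Psi$ to $O(\Psi/\theta)$.

\paragraph{Matching Along Spread Lists} Suppose that some unmatched nodes $v$ have nonempty lists $N_v$ of at most $D$
unmatched neighbors, and that $\sum_{v:u\in N_v}1/|N_v|\le\theta^{-8}$ for all $u$. We call such lists \emph{spread}. We
can then match all their owners, except for weight $13\Psi/\theta$.

Indeed, apply Lemma~\ref{lem:round} to the arcs $(v,u)$ with $u\in N_v$, with values $\theta^3/|N_v|$. Arcs with the same
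head conflict. The arcs out of $v$ form a set, which has the weight of $v$. Except for weight $12\Psi/\theta$, each owner
obtains at least $\theta$ heads that no other owner obtains, and it picks the lightest of them. The picked nodes have
total weight at most $\Psi/\theta$. Match every node that picks, and is not itself picked, to its pick. These edges are
disjoint.

The phase treats three cases, one after the other.

\paragraph{Case A, Large Degree} Let $Y$ be the set of active nodes with $d_v=D$. Each of them marks $D$ unmatched
neighbors. Let $R$ be the set of nodes with at least $4a$ marks, and let $m$ be the number of marks on $R$. By sparsity,
$m\le2a(|Y|+|R|)\le2a|Y|+m/2$, so $m\le4a|Y|$. Thus all but $8a|Y|/D\le|Y|/\theta$ nodes of $Y$ have marked at least $D/2$
nodes outside $R$. These nodes outside $R$ form spread lists, since $8a/D\le\theta^{-8}$, and we match along them. All nodes
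of $Y$ have the same weight, so the unmatched part of $Y$ has weight $O(\Psi/\theta)$.

\paragraph{Case B, Many Busy Neighbors} Now let $Y$ be the set of active nodes with $d_v<D$, and keep the present values
$d_v$ fixed for the rest of the phase. Call an unmatched node $u$ \emph{busy} if
$\sum_{v\in Y\cap N(u)}1/d_v\ge\theta^{-9}$. For each busy $u$, choose a minimal set of arcs $(v,u)$ with $v\in Y\cap N(u)$
and $\sum1/d_v\ge\theta^{-9}$. This sum is then at most $2\theta^{-9}$. The chosen arcs are the elements, and $(v,u)$ has value
$\theta^{-6}/d_v$. Arcs with a common endpoint conflict. The arcs in conflict with a given arc have total value at most
$2(\theta^{-6}+2\theta^{-15})\le\theta^{-5}$.

Each $v\in Y$ with at least $d_v/2$ busy neighbors defines a set, which has the weight of $v$ and consists of the elements
with head in $N(v)$. Its value is at least $d_v\theta^{-15}/2\ge\theta^3$. Lemma~\ref{lem:round} returns a matching, which we
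add. Except for weight $12\Psi/\theta$, each such $v$ loses at least $d_v\theta^{-17}/2$ neighbors. Its weight is then
multiplied by at most $e^{-\theta/2}$.

\paragraph{Case C, Few Busy Neighbors} Every other node $v\in Y$ that is still unmatched lists its neighbors that were not busy
and are still unmatched. If the list has fewer than $d_v/4$ nodes, then $v$ has lost a quarter of its neighbors, and its weight
has been multiplied by less than $1/\theta$. The other lists are spread, since $4\theta^{-9}\le\theta^{-8}$. We match along them.

\paragraph{The Overall Effect} Initially $\Psi\le D^{\theta^{18}}|A|\le2^s|A|$. After $O(s/\log\theta)$ phases, which take $O(s)$
rounds, the set $Z$ of active nodes has $|Z|\le\Psi\le2^{-s}|A|$. Remove $Z$. The remaining nodes of $A$ have degree below
$\theta^{19}\le s$. Orient the edges inside $A$ by identifiers, and all other edges out of $A$. Lemma~\ref{lem:PR} now finds a
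maximal matching of the remainder in $O(s)$ rounds.
\end{proof}

\subsection{High Degrees}\label{sec:high}

Let $\alpha=\log n/\log\log n$ and $\Lambda=2^{\lceil\sqrt{\log n}\rceil}$. Let $\cS(a)$ be the family of sets $U$ for which $G[U]$
is $a$-sparse. This subsection proves the following lemma.

\begin{lemma}\label{lem:high}
Let $\log^{0.85}n\le\tau\le\alpha$, let $2^{10\tau}\le a\le n$, and let $j=\tau^2/(50\alpha)$. There is an $O(\tau)$-round reduction from
$\cS(a)$ to $\cS(a2^{-j})$ of strength $\tau/8$.
\end{lemma}

\paragraph{Roadmap} Put $b=a2^{-j}$, $\theta=2^\tau$, and $h=a\Lambda^4$. Note that $j\le\tau/50$ and $\log\Lambda=o(j)$. We use only the
edges of $G[U]$ that touch $A$, so $|M|\le|A|$. We will find $M$ and $Z$ such that each unmatched node of $A\setminus Z$ has at most $b$
unmatched neighbors in $U$. Since $U\setminus A\in\cS(b)$, this implies $U\setminus(V(M)\cup Z)\in\cS(b)$. Step~1 bounds the degrees and
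Step~2 forms groups. Step~3 describes a random process, which Step~4 simulates deterministically. Step~5 matches the nodes whose degree
is still too large.

\paragraph{Step 1, Bounding the Degrees}

\begin{lemma}\label{lem:expand}
Each of the following can be done deterministically in $O(\sqrt{\log n})$ rounds.
\begin{itemize}
\item[(i)] Suppose that each node of a set $Y$ has a list of at least $\Lambda^2r$ neighbors, and that each node is on at most $r$ lists,
for an integer $r\ge1$. Find a matching that covers $Y$.
\item[(ii)] In an $a$-sparse graph, for any $a\ge1$, find a matching that covers all nodes of degree at least $a\Lambda^4$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Split each list into $\Lambda$ parts of size at least $\Lambda r$, and apply Lemma~\ref{lem:hall} with the parts as left nodes. Each node
of $Y$ obtains $\Lambda$ \emph{children}, and no node has two parents. Distinct walks of the same length from parents to children end in
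distinct nodes. So from each $v\in Y$, some such walk leaves $Y$ within $\log_\Lambda n+1$ steps. Let $v$ point to the next node on a shortest
one. The pointers form disjoint paths of length $O(\sqrt{\log n})$ that end outside $Y$. Take every other edge of each path, starting with
the first.

(ii) By $\Lambda$-peeling, we get an orientation with out-degree at most $r=\lceil2a\Lambda\rceil$. A node of degree at least $a\Lambda^4$ has
at least $\Lambda^2r$ in-neighbors. Use these as its list in (i).
\end{proof}

Apply part (ii), and let $G'$ be the graph that remains. Its degrees are below $h$. From now on, neighborhoods refer to the fixed graph $G'$.
Let $\deg_A(u)=|N(u)\cap A|$.

\paragraph{Step 2, Leaders} Let $A'$ be the set of nodes $v\in A$ that have a neighbor $u$ with $\deg_A(u)\ge\theta^5$. Each $v\in A'$ chooses one
such $u$ and defines the set $S_v=N(u)\cap A\subseteq A'$, of weight 1. Apply Lemma~\ref{lem:round} with elements $A'$, values $\theta^{-2}$,
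price $\theta^2$, and no conflicts. Here $w^*=2|A'|$. So $|X|\le6|A|/\theta$, and at most $24|A|/\theta$ sets miss $X$. Each $v\in A'$ takes a node
of $S_v\cap X$ as its \emph{leader}, or itself if there is none. After $O(\tau)$ rounds, every node of $A'$ thus has a leader within distance 2,
and there are at most $30|A|/\theta$ leaders.

\paragraph{Step 3, A Random Process} An \emph{arc} is a pair $(v,w)$ of adjacent unmatched nodes with $v\in A'$. Let $d_v$ be the number of arcs out
of $v$, and let $y_w$ be the sum of $1/d_v$ over the arcs $(v,w)$. In one step, each $v\in A'$ uses a uniform number $\xi_v\in[0,1]$ to draw at most
one arc. It draws $(v,w)$ with probability
\[x_{vw}=\frac1{8d_v\max\{1,y_w\}}.\]
A drawn arc joins the matching if it shares no endpoint with another drawn arc.

Consider any node $u$ of $G'$, matched or not. Let $\psi_u\le h^2$ be the number of arcs with tail in $N(u)$ before the step. Let $n_u(w)\le2h$ be
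the number of these arcs that contain $w$. Let $g_u$ be the sum of $n_u(w)$ over the nodes $w$ that are matched in the step. The step decreases
$\psi_u$ by at least $g_u/2$. The \emph{cost} of $u$ in the step is
\[f_u=\frac{\deg_A(u)}{16h^3}\cdot\max\{0,\ \psi_u/16-g_u\}.\]

\begin{lemma}\label{lem:proc}
Whichever nodes are unmatched before the step, the following hold.
(i) $\mathbb Ef_u\le\eps_u$, where $\eps_u=\deg_A(u)h^{-3/2}$.
(ii) Changing one number $\xi_v$ changes the vector $(f_u)_u$ by at most $1$ in $\ell_1$-norm.
\end{lemma}

\begin{proof}
At each node, the outgoing arcs have total probability at most $1/8$, and so do the incoming arcs. Hence $(v,w)$ joins the matching with probability
at least $x_{vw}/2$. For fixed $v$, summing over its arcs $(v,w)$ gives
\[\sum_w\big(\Pr[v\text{ gets matched}]+\Pr[w\text{ gets matched}]\big)
\ge\frac12\sum_w\frac{1+y_w}{8\max\{1,y_w\}}\ge\frac{d_v}{16}.\]
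Thus $\mathbb Eg_u\ge\psi_u/16$.

Deleting a drawn arc changes the outcome for at most four nodes: either the arc was in the matching, or at most one arc at each of its endpoints enters
the matching. Conversely, for a fixed node $w$, the deletion of at most two drawn arcs changes the outcome for $w$. If $w$ is in two or more drawn arcs,
the deleted arc must be one of exactly two arcs at $w$. If $w$ is in one drawn arc, the deleted arc must be that arc or the only drawn arc adjacent to it.

Let $g_u^{(v)}$ be the value of $g_u$ when the arc drawn by $v$, if any, is deleted. By Cauchy--Schwarz,
\[\sum_v(g_u-g_u^{(v)})^2\le8\sum_wn_u(w)^2\le8\cdot2h\cdot2\psi_u\le32h^3.\]
So $\operatorname{Var}g_u\le32h^3$ by Lemma~\ref{lem:conc}(i). Therefore $\mathbb E\max\{0,\psi_u/16-g_u\}\le\sqrt{32h^3}$, which gives (i).

Changing $\xi_v$ changes the outcome for at most eight nodes $w$. Each of them lies in at most $2h$ arcs, so $\sum_un_u(w)\le2h^2$. As $\deg_A(u)\le h$,
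this gives (ii).
\end{proof}

\paragraph{Step 4, Simulation with Delayed Information} Let $\psi^*=b^2/\Lambda^3$. We run the process for $J=\lceil64\ln(h^2/\psi^*)\rceil=O(j)$ steps.

\begin{lemma}[Simulation Lemma]\label{lem:sim}
In $O(\tau)$ rounds one can execute $J$ steps with deterministically chosen numbers $\xi_v$, such that the total cost over all nodes and steps is at most
$\theta^{-1/4}|A|$.
\end{lemma}

\begin{proof}
We use a table $\xi(v,t,\omega)$, indexed by identifiers, steps, and seeds $\omega\in\{1,\dots,Q\}$, where $Q=n^6$. In step $t$, each leader chooses a seed.
A node $v\in A'$ whose leader chooses $\omega$ uses $\xi_v=\xi(v,t,\omega)$.

The \emph{status} of a node says whether it is matched. There is a constant $\rho$ such that the cost and the new status of $u$ depend only on the input, the old
statuses, and the numbers $\xi_v$ within distance $\rho-2$ of $u$. In this proof, distances and rounds refer to the $\rho$-th power of $G'$, which costs a constant
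factor in time. The cost and the new status of $u$ then depend only on the statuses and seeds in $B(u,1)$.

\paragraph{Windows} Let $\kappa=\theta^{1/10}$, $I=\lceil10\log n/\tau\rceil$, and $\sigma=\lceil100\alpha/\tau\rceil$. Define radii and delays by
\[r_0=0,\qquad\delta_i=1+\lfloor r_i/\sigma\rfloor,\qquad r_{i+1}=r_i+2\delta_i .\]
We have $r_{i+1}+\sigma\le(1+2/\sigma)(r_i+\sigma)$. Moreover, $2I/\sigma\le0.22\log\log n$ and $\sigma=O(\log^{0.15}n)$. Hence
$r_I\le\sigma e^{2I/\sigma}\le\sqrt{\log n}$.

Since $\kappa^I\ge n$, each node $u$ has an index $i<I$ with $|B(u,r_{i+1})|\le\kappa|B(u,r_i)|$. Let $i(u)$ be the least one, and let
$\ell(u)=\lfloor\log|B(u,r_{i(u)})|\rfloor$. Each triple $(c,i,\ell)$ with $c$ a node, $0\le i<I$, and $0\le\ell\le\log n$ defines a \emph{window}
\[W=\{u\in B(c,r_i):i(u)=i,\ \ell(u)=\ell\}\]
of weight $\lambda_W=2^{-\ell}$. Windows of different triples count as different. There are at most $n^2$ windows. Let $W^+$ be the set of nodes within distance
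$\delta_i$ of $W$. For all nodes $u$ and $v$,
\begin{equation}\label{eq:cover}
1\le\sum_{W\ni u}\lambda_W\le2,\qquad\qquad\sum_{W:\,v\in W^+}\lambda_W\le\kappa\log^2n .
\end{equation}
The first bound holds because $u$ lies in exactly $|B(u,r_{i(u)})|$ windows, each of weight $2^{-\ell(u)}$. For the second, fix $(i,\ell)$ and suppose that $v\in W^+$
for some window of this type. Take $u\in W$ within distance $\delta_i$ of $v$. The centers of all windows of this type with $v\in W^+$ lie in
$B(v,r_i+\delta_i)\subseteq B(u,r_{i+1})$. So there are at most $\kappa2^{\ell+1}$ of them. Summing over $(i,\ell)$ gives at most $2\kappa I(\log n+1)\le\kappa\log^2n$.

\paragraph{The Table} Fix a window $W$ with index $i$ and a step $t$. Let $t_0=\max\{0,t-\delta_i\}$, and fix the statuses after step $t_0$. A \emph{scenario} assigns a
seed to each leader in $W^+$ for each of the steps $t_0+1,\dots,t$. The scenario, the table, and the statuses on $W^+$ after step $t_0$ determine the total cost $F_W$ of
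the nodes of $W$ in step $t$. Let $N_W=|A'\cap W^+|$, and let $\Gamma_W$ be the number of leaders in $W^+$. A scenario is \emph{harmful} if
\[F_W>\sum_{u\in W}\eps_u+\sqrt{N_W\,\Gamma_W\,J\ln(2Q)} .\]
Scenarios are \emph{disjoint} if their sets of step-$t$ seeds are disjoint. We claim that for some table, there are never $n^3$ pairwise disjoint harmful scenarios.

Choose all entries independently and uniformly, and condition on those of the steps before $t$. For a fixed scenario, $F_W$ is then a function of at most $N_W$ entries of
step $t$. By Lemma~\ref{lem:proc}, its mean is at most $\sum_{u\in W}\eps_u$, and one entry changes it by at most 1. If $\Gamma_W=0$, it depends on no entry, and no scenario is
harmful. Otherwise, by Lemma~\ref{lem:conc}(ii), the scenario is harmful with probability at most $(2Q)^{-J\Gamma_W}$. There are at most $Q^{J\Gamma_W}$ scenarios, and disjoint
scenarios read different entries of step $t$. So $n^3$ pairwise disjoint harmful scenarios exist with probability at most $2^{-n^3}$. There are only $2^{O(n^2)}$ choices of
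$G'$, $A$, the assignment of leaders, $W$, $t$, and the statuses after step $t_0$. A union bound proves the claim. Fix such a table.

\paragraph{The Algorithm} First, each node collects the input within radius $O(r_I)$. It then knows all windows $W$ for which it lies in $W^+$, and the input needed to evaluate
their scenarios. Before each step, the nodes flood all past statuses for $2\sigma+2$ rounds. Any two nodes of $W^+$ are at distance at most $2(r_i+\delta_i)\le(2\sigma+2)\delta_i$.
So when step $t$ is due, all leaders in $W^+$ know the statuses on $W^+$ after step $t_0$. For $t_0=0$, these are part of the input.

By a fixed rule, these leaders all compute the same maximal collection of pairwise disjoint harmful scenarios. The step-$t$ seeds of this collection are \emph{forbidden} by $W$.
There are fewer than $n^4$ of them. Each leader can therefore choose a seed that is not forbidden by any window $W$ for which it lies in $W^+$. For each window, the scenario that
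actually occurs is then disjoint from the whole collection. By maximality, it is not harmful.

By \eqref{eq:cover} and Cauchy--Schwarz, the total cost of a step is at most
\begin{align*}
\sum_W\lambda_WF_W&\le2\sum_u\eps_u+\sqrt{J\ln(2Q)}\,
\Big(\sum_W\lambda_WN_W\Big)^{1/2}\Big(\sum_W\lambda_W\Gamma_W\Big)^{1/2}\\
&\le\frac{2|A|}{\sqrt h}+\sqrt{J\ln(2Q)}\cdot\kappa\log^2n\cdot\sqrt{30/\theta}\cdot|A| .
\end{align*}
Over $J=O(\log n)$ steps, this adds up to at most $\theta^{-2/5}\poly(\log n)|A|\le\theta^{-1/4}|A|$. The number of rounds is
$O(r_I+\sigma J)=O(\sqrt{\log n}+j\alpha/\tau)=O(\tau)$.
\end{proof}

\paragraph{Step 5, The Remaining Nodes}

\begin{proof}[Proof of Lemma~\ref{lem:high}]
Run Steps 1, 2, and 4. Call $u$ \emph{bad} if $\psi_u/16-g_u>\psi^*/32$ in some step, and \emph{good} otherwise. By Lemma~\ref{lem:sim},
$\sum_{u\text{ bad}}\deg_A(u)\le512h^3\theta^{-1/4}|A|/\psi^*$. Let $Z$ be the set of nodes of $A$ with at least $b/2$ bad neighbors. Then
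\[|Z|\le\frac{1024h^3}{b\psi^*}\,\theta^{-1/4}|A|=2^{10+3j}\Lambda^{15}\theta^{-1/4}|A|\le2^{-\tau/8}|A|.\]

For a good node $u$, each step with $\psi_u\ge\psi^*$ has $g_u\ge\psi_u/32$, and so multiplies $\psi_u$ by at most $63/64$. Hence $\psi_u\le\psi^*$ at the end.

Let $Y$ be the set of unmatched nodes of $A\setminus Z$ that still have more than $b$ unmatched neighbors. Each of them lists its good unmatched neighbors, of which there are at
least $b/2$. Consider a good node $u$. If $\deg_A(u)\ge\theta^5$, then each of its neighbors in $Y$ lies in $A'$ and contributes more than $b$ to $\psi_u$. So $u$ is on at most
$\psi^*/b=b/\Lambda^3$ lists. Otherwise, $u$ is on fewer than $\theta^5\le b/\Lambda^3$ lists. Lemma~\ref{lem:expand}(i) with $r=\lfloor b/\Lambda^3\rfloor$ now matches all of $Y$. This
achieves the goal stated in the roadmap, in $O(\tau)$ rounds overall.
\end{proof}

\subsection{Wrap-Up: All Degrees}

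\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a_0=n$. As long as $\log a_i>\log^{0.9}n$, define
\[\tau_i=\min\Big\{\alpha,\frac{\log a_i}{11}\Big\},\qquad j_i=\frac{\tau_i^2}{50\alpha},\qquad
L_i=\Big\lceil\frac\alpha{\tau_i}\Big\rceil,\qquad a_{i+1}=a_i2^{-L_ij_i}.\]
Then $\tau_i\ge\log^{0.85}n$ and $\tau_i/50\le L_ij_i\le\tau_i/25$, so $a_{i+1}\ge2^{10\tau_i}$. Hence Lemma~\ref{lem:high} applies to each link of the chain of families
$\cS(a_i2^{-lj_i})$, $l=0,\dots,L_i$. As $2L_i\tau_i/8\le\alpha$, Lemma~\ref{lem:pipe} yields an $O(\alpha)$-round reduction from $\cS(a_i)$ to $\cS(a_{i+1})$ of strength $\alpha$.

From one index to the next, $\log a_i$ decreases by at least $\alpha/50$ or by at least a $1/550$-fraction. So the sequence ends at an index $L=O(\log\log n)$. Apply Lemma~\ref{lem:pipe}
a second time, now to $\cS(a_0)\supseteq\dots\supseteq\cS(a_L)$, with $s=\alpha$, $s'=2L\alpha+\log n=O(\log n)$, and $A=U=V$. After $O(\log n)$ rounds, the unmatched nodes induce a
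$2^{\log^{0.9}n}$-sparse graph. Lemma~\ref{lem:expand}(ii) brings its maximum degree below $2^{2\log^{0.9}n}$. Lemma~\ref{lem:mid} completes the matching to a maximal one.
\end{proof}

\section{Extensions and Corollaries}

\subsection{Approximate Maximum Matching}

Let $M^*$ be a maximum matching. A fractional matching assigns values $x_e\ge0$ to the edges such that the sum $x(v)$ at each node $v$ is at most 1.

\begin{lemma}\label{lem:apx}
Given a fractional matching of total value at least $|M^*|/c$, for a constant $c\ge1$, a matching of size $\Omega(|M^*|)$ can be computed deterministically in $O(\log^{2/3}n)$ rounds.
\end{lemma}

\begin{proof}
Round the values down to multiples of $n^{-3}$. The total stays at least $|M^*|/(2c)$. Let $S$ be the set of nodes with $x(v)\ge1/(8c)$. Since $V(M^*)$ is a vertex cover, the edges that
avoid $S$ have total value at most $|M^*|/(4c)$. So $|S|\ge|M^*|/(4c)$.

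Apply Lemma~\ref{lem:sample} with degree bound $n$ and $K=2^{\log^{1/3}n}$. Each $v\in S$ takes $D=2k$ samples with $\mu_v(u)=x_{uv}/x(v)$, and the other nodes take none. Let $H$ join each
node to its samples. If $Y$ is a vertex cover of $H$, then
\[D(|S|-|Y|)\le X(S,Y)\le\tfrac32\cdot8cD|Y|+\tfrac D2(|S|+|Y|).\]
Hence $|Y|=\Omega(|M^*|)$.

We bound the degrees as in \cite{Sol18}. A node that is sampled more than $2D$ times keeps only $2D$ of these samples. The resulting graph $H'$ has maximum degree at most $3D$. If $Y'$ is a
vertex cover of $H'$, then at most $|Y'|/2$ nodes outside $Y'$ have discarded a sample, as each of them keeps $2D$ samples from $Y'$. Adding these nodes to $Y'$ gives a vertex cover of $H$. So
$|Y'|=\Omega(|M^*|)$, and $H'$ has a matching of size $\Omega(|M^*|)$. The algorithm of \cite[Theorem 1.1]{Fis17} finds a 3-approximate maximum matching of $H'$ in
$O(\log^2D+\log^*n)=O(\log^{2/3}n)$ rounds.
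\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apx}]
A matching of expected size $\Omega(|M^*|)$ can be found by randomized algorithms in $O(\log\Delta/\log\log\Delta)$ rounds \cite{BCGS17} and in $O(\log n/\log^2\log n)$ rounds \cite{Dav26}. By
dropping adjacent output edges, we may assume that the output is always a matching. Within the same time bounds, each edge can deterministically compute its probability of being in the output.
These probabilities form a fractional matching, so Lemma~\ref{lem:apx} gives a constant approximation.

As in \cite{Fis17}, we repeat this on the unmatched nodes. Each repetition shrinks the maximum matching of the remainder by a constant factor. After $O(\log\frac1\eps)$ repetitions it has size at
most $\eps|M^*|/5$. Adding it would make our matching $M$ maximal, so $|M|\ge(\frac12-\frac\eps5)|M^*|\ge|M^*|/(2+\eps)$.
\end{proof}

\subsection{Randomized Maximal Matching}

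\begin{proof}[Proof of Corollary~\ref{cor:rand}]
The shattering algorithm of \cite{BEPS16} (see also \cite{GHMN26}) finds a matching in $O(\log\Delta+\log\log n)$ rounds such that, with high probability, the unmatched nodes form components of size
$\poly(\log n)$. Let $n'$ be a sufficiently large power of $\lceil\log n\rceil$, and let $T=O(\log\log n)$ be the running time of Theorem~\ref{thm:main} for parameter $n'$.

One step of Linial's color reduction \cite{Lin92} turns a proper $n$-coloring of a graph of degree $d$ into a proper $O(d^2\log n)$-coloring. Applied to the $(2T+4)$-th power of each component, it takes
$O(T)$ rounds and gives labels from $\{1,\dots,n'\}$ that are distinct within every ball of radius $T+2$. Run Theorem~\ref{thm:main} with these labels as identifiers. Around any node, the execution agrees
with one in which all identifiers of the component are distinct. Since being a maximal matching is a local condition, the output is correct.
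\end{proof}

\end{document}
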